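\documentclass[12pt,reqno]{amsart}
\usepackage{amssymb,a4wide}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{prop}[theorem]{Proposition}
\newtheorem*{thmA}{Theorem A}
\newtheorem*{thmB}{Theorem B}
\newtheorem*{corC}{Corollary C}
\newtheorem*{thmD}{Theorem D}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\Z}{\mathbb Z}
\newcommand{\C}{\mathbb C}
\newcommand{\F}{\mathbb F}
\newcommand{\A}{\mathbb A}
\newcommand{\OO}{\mathcal O}
\newcommand{\MM}{\mathcal M}
\newcommand{\BB}{\mathcal B}
\newcommand{\EE}{\mathcal E}
\newcommand{\TT}{\mathcal T}
\newcommand{\fg}{\mathfrak g}
\newcommand{\ft}{\mathfrak t}
\newcommand{\fa}{\mathfrak a}
\newcommand{\fm}{\mathfrak m}
\newcommand{\fz}{\mathfrak z}
\newcommand{\ov}{\overline}
\newcommand{\wh}{\widehat}
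\newcommand{\wt}{\widetilde}
\newcommand{\ka}{\kappa}
\newcommand{\Ga}{\Gamma}
\newcommand{\La}{\Lambda}
\newcommand{\Si}{\Sigma}
\newcommand{\sco}{\mathrm{sc}}
\DeclareMathOperator{\ad}{ad}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Bun}{Bun}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Pic}{Pic}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\inv}{inv}
\DeclareMathOperator{\vol}{vol}
\DeclareMathOperator{\GL}{GL}
\DeclareMathOperator{\SL}{SL}
\DeclareMathOperator{\PGL}{PGL}
\DeclareMathOperator{\SO}{SO}
\DeclareMathOperator{\Sp}{Sp}
\DeclareMathOperator{\PSp}{PSp}

\title[Endoscopy for indecomposable bundles]{Endoscopy for indecomposable principal bundles on curves over finite fields}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
Schiffmann conjectured, and Mellit proved, that the number of absolutely indecomposable vector bundles of a given rank on a curve over a finite field does not depend on the degree. We determine, in large characteristic, the split simple groups $G$ for which the same holds for $G$-bundles. Apart from the simply connected groups, these are exactly the groups of type $A$ and the groups $\SO_n$ with $n\equiv 2,3 \bmod 4$. For every split semisimple group we give an exact formula for the dependence on the degree in terms of endoscopic groups. We also show that the stable part of the count is the same in types $B_n$ and $C_n$.
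\end{abstract}

\maketitle

\section{Introduction}

\subsection{Counting indecomposable bundles}

Let $X$ be a smooth projective geometrically connected curve of genus $g$ over a finite field $k=\F_q$. Schiffmann \cite{Sch} computed the number of absolutely indecomposable vector bundles of rank $n$ and degree $d$ on $X$. For coprime $n$ and $d$ he identified it, up to a power of $q$, with the number of stable Higgs bundles. He conjectured that it does not depend on $d$. This was proved by Mellit \cite{Mel}; a different proof for degrees prime to $n$ is given in \cite{GWZ1}.

Dobrovolska, Ginzburg and Travkin \cite{DGT}, following the work \cite{HLRV} on quivers, related the count in any degree to Higgs fields with a simple pole. Jakob and Yun \cite{JY} extended this relation to an arbitrary reductive group $G$, and studied elliptic curves in detail.

The subject of this paper is the analog of Schiffmann's conjecture for $G$-bundles, which to our knowledge had not been decided. Mellit's proof goes through an explicit formula, and no such formula is known for general $G$. We do not find one either. Instead, we compute the \emph{differences} between the counts in different degrees, using the stabilization of the trace formula for the Lie algebra.

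\subsection{Indecomposable $G$-bundles}\label{setup-sec}

We always assume that $X$ has a rational point $x$, and that the characteristic $p$ of $k$ exceeds a constant depending only on the rank of the group. We set $\ov X=X\otimes\ov k$ and $X_m=X\otimes\F_{q^m}$. We write $\deg:\pi_1(X)\to\wh\Z$ for the projection to the Galois group of $k$.

By a \emph{group over $X$} we mean a quasi-split reductive group scheme $G$. It is given by a based root datum together with an action $\rho_G$ of $\pi_1(X)$ on it through a finite quotient. We denote by $\La$ the lattice of cocharacters, by $\Phi\supset\Phi^+$ the roots, and by $W$ the Weyl group. The dual group $\wh G$ has maximal torus $\wh T=\Hom(\La,\C^*)$. We call $G$ \emph{elliptic} if $W$ and $\pi_1(\ov X)$ have no common nonzero invariants in $\La$. Every semisimple group is elliptic.

\begin{definition}
Let $G$ be semisimple. A $G$-bundle $E$ is \emph{absolutely indecomposable} if the neutral component of the algebraic group $\Aut(E)$ is unipotent. We set
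$$A(G)=A(G,X):=\sum_E\frac1{|\pi_0(\Aut E)(k)|},$$
where the sum is over the isomorphism classes of absolutely indecomposable $G$-bundles on $X$. For split $G$ and $d\in\pi_1(G)$, we denote by $A_d(G)$ the contribution of the bundles of degree $d$.
\end{definition}

By Lang's theorem, $A(G)$ is the number of isomorphism classes of indecomposable $G$-bundles on $\ov X$ that are fixed by the Frobenius. For $G=\PGL_n$, the number $A_d(G)$ is Schiffmann's number divided by $|\Pic^0(X)|$. We set $a_n(X):=A_0(\PGL_n,X)$.

\subsection{Endoscopic data and the stable count}

For $\ka\in\wh T$, let $\Phi_\ka$ be the set of roots $\alpha$ with $\ka(\alpha^\vee)=1$. Let $W_\ka$ be its Weyl group, and set $\Phi_\ka^+=\Phi_\ka\cap\Phi^+$.

\begin{definition}\label{endo-def}
Let $G$ be semisimple, and let $z$ be an element of the center $Z(\wh G)$, with $z=1$ unless $G$ is split. We denote by $\EE(G,z)$ the set of pairs $(\ka,\rho)$, where $\ka\in\wh T$ and $\rho$ is a continuous action of $\pi_1(X)$ on $\La$, such that
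\begin{enumerate}
\item $\rho(s)\in W\rho_G(s)$ and $\rho(s)\Phi^+_\ka=\Phi^+_\ka$ for all $s$;
\item $\rho(s)\ka=z^{\deg s}\ka$ for all $s$;
\item the group $H_{\ka,\rho}$ over $X$ defined by $(\La,\Phi_\ka,\rho)$ is elliptic.
\end{enumerate}
\end{definition}

This set is finite. Indeed, (2) and (3) leave finitely many possibilities for $\ka$, and $\pi_1(X)$ is topologically finitely generated.

\begin{definition}\label{S-def}
The \emph{stable count} $S(G)=S(G,X)$ of an elliptic group is defined by the following two rules.
\begin{enumerate}
\item If $C$ is the connected center of $G$, then
$$S(G)=S(G_{\ad})\cdot q^{(g-1)\dim C}L(1,X^*(C)),$$
where $L$ denotes the Artin $L$-function.
\item If $G$ is adjoint, then
$$A(G)=\sum_{(\ka,\rho)\in\EE(G,1)}\frac{|W_\ka|}{|W|}\,S(H_{\ka,\rho}).$$
\end{enumerate}
\end{definition}

In (2), the central elements $\ka$ contribute $|Z(\wh G)^{\pi_1(X)}|\,S(G)$, and all the other terms involve groups with fewer roots. So these rules determine $S$ by induction, from the total counts for adjoint groups. Our first result says that $S$ then determines the count for every isogeny type and in every degree. We view $z\in Z(\wh G)$ as a character of $\pi_1(G)$.

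\begin{thmA}
Let $G$ be split semisimple. For every $z\in Z(\wh G)$ one has
$$\sum_{d\in\pi_1(G)}z(d)\,A_d(G)=\sum_{(\ka,\rho)\in\EE(G,z)}\frac{|W_\ka|}{|W|}\,S(H_{\ka,\rho}).$$
\end{thmA}

\subsection{Dependence on the degree}

By a simple group we mean a semisimple group with irreducible root system.

\begin{thmB}
Let $G$ be a split simple group which is not simply connected.

\noindent
(1) If $G$ is of type $A$, or $G=\SO_n$ with $n\equiv2,3\bmod4$, then $A_d(G,X)$ is independent of $d$ for every $X$.

\noindent
(2) For any other $G$ and every $X$ of genus $g\ge2$, there are infinitely many $m$ for which $A_d(G,X_m)$ depends on $d$.
\end{thmB}

For adjoint groups, Theorem A can be read off a Dynkin diagram. Recall that the center of a simply connected simple group acts on its extended Dynkin diagram.

\begin{corC}
Let $G$ be split, simple and adjoint, and let $V$ be the set of vertices of the extended Dynkin diagram of $\wh G$. Then
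$$\sum_d z(d)A_d(G)=\sum_{v\in V,\ zv=v}S(H_{v,z}).$$
Here $H_{v,z}$ is the quasi-split adjoint group over $k$ whose dual group has the diagram $V\setminus\{v\}$, with the Frobenius acting by $z$. In particular, if $E_6$ denotes the adjoint group, then
$$A_0(\SO_5)-A_1(\SO_5)=a_2(X_2),\qquad A_0(E_6)-A_{\pm1}(E_6)=a_3(X_3).$$
\end{corC}

The right-hand sides of the last two identities are known explicitly by \cite{Sch}.

\subsection{Langlands duality}

Dual groups do not have the same number of indecomposable bundles in general. However, the discrepancy is entirely endoscopic.

\begin{thmD}
One has $S(\SO_{2n+1})=S(\PSp_{2n})$ for all $n$.
\end{thmD}

For example, for $n=3$ this combines with Corollary C to give
$$A(\SO_7)-A(\PSp_6)=a_2\cdot A(\SO_5)-2a_2^3-a_4 .$$

The main external inputs are Ng\^o's standard and nonstandard fundamental lemmas \cite{Ngo} (see also \cite{GWZ2}). The interpretation of endoscopy in terms of Hitchin fibers is due to Ng\^o. The trace formula for the Lie algebra was used to count indecomposable vector bundles by Chaudouard \cite{Ch}, and Higgs bundles with prescribed residues by Yu \cite{Yu}.

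Here is the plan of the paper. In Section \ref{higgs-sec} we express $A(G)$ in terms of Higgs fields with a generic residue at $x$. The genericity leaves only regular elliptic terms in the trace formula. In Section \ref{stab-sec} we stabilize these terms and prove Theorems A and D. The key point is Lemma \ref{sign-lem}: the transfer factor at $x$ turns the sign character of $W$ into that of $W_\ka$. In Section \ref{degree-sec} we estimate the stable counts and prove Theorem B and Corollary C. In Appendix \ref{ell-app} we compare our formulas with a direct count in genus one.

\section{Higgs fields with a generic residue}\label{higgs-sec}

In Sec.\ \ref{generic-sec} we define generic residues and the corresponding stacks of Higgs bundles. In Sec.\ \ref{aut-sec} we collect some facts on automorphism groups, and in Sec.\ \ref{fourier-sec} we prove the counting formula. For groups defined over $k$, a formula of this kind is the first main result of \cite{JY}. We give a proof, since we also need groups that are not constant over $X$.

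\subsection{Generic residues}\label{generic-sec}

Let $G$ be a group over $X$. We set
$$\ft=\La\otimes\ov k,\qquad N=|\Phi^+|,\qquad e(G)=(g-1)\dim G+N.$$
By a subsystem of $\Phi$ we mean a subset $\Psi$ that is stable under its own reflections. Let $\ft_\Psi\subset\ft$ be the span of the coroots of $\Psi$. Let $\xi\mapsto\xi_\Psi$ be the projection to $\ft_\Psi$ along the common kernel of the roots in $\Psi$.

\begin{definition}
An element $\xi\in\ft$ is \emph{generic} if $\sum_{u\in\Si}u(\xi_\Psi)\ne0$ for every subsystem $\Psi\subset\Phi$ and every subgroup $\Si\subset\Aut(\Psi)$ with $\ft_\Psi^\Si\neq0$.
\end{definition}

A generic element is regular (take $\Psi$ of rank one), and it stays generic when $\Phi$ is replaced by a subsystem. For semisimple $G$, it is not orthogonal under the Killing form $\langle\,,\rangle$ to any nonzero subspace $\ft^\Si$ with $\Si\subset\Aut(\Phi)$.

Let $F=k(X)$, let $\Ga$ be the Galois group of a separable closure $F^s$, and let $\ov\Ga\subset\Ga$ be the Galois group of $F\otimes\ov k$. Fix a place $\ov x$ of $F^s$ over $x$ and a Frobenius element $\sigma\in\Ga$ at $\ov x$. A \emph{generic family} $\xi=(\xi_w)_{w\in W}$ consists of generic elements satisfying
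$$w\rho_G(\sigma)\,\sigma(\xi_w)=\xi_w,$$
where the second $\sigma$ acts on the coefficients. Such families exist: one has to avoid a number of proper subspaces that is bounded in terms of the rank.

The canonical class of $X$ is a square in $\Pic(X)$ (see \cite{Arm}). So we can fix a rational $1$-form $\eta$ whose divisor is even and does not contain $x$. Write $\operatorname{div}(\eta)+x=\sum_vn_v v$. Choose uniformizers $t_v$ such that $\eta/t_x$ has residue $1$ at $x$.

\begin{definition}
We denote by $\BB_G(\xi_w)$ the set of $a\in\La\otimes F^s$ such that
\begin{enumerate}
\item for each $s\in\Ga$ there is $\rho_a(s)\in W\rho_G(s)$ with $\rho_a(s)\,s(a)=a$;
\item $t_v^{n_v}a$ is integral at all places over $v$, for every $v$;
\item the reduction of $t_xa$ at $\ov x$ is $\xi_w$.
\end{enumerate}
\end{definition}

Since $\xi_w$ is regular, $\rho_a$ is a well defined homomorphism and $\rho_a(\sigma)=w\rho_G(\sigma)$. We denote by $T_a$ the torus over $F$ defined by $(\La,\rho_a)$.

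The element $\xi_w$ determines a regular semisimple orbit $\Omega_w$ in the fiber $\fg_x$, defined over $k$. Let $\MM_w$ be the stack of pairs $(E,\phi)$, where $E$ is a $G$-bundle and $\phi\in H^0(X,\ad E\otimes\omega_X(x))$ has residue in $\Omega_w$. The characteristic polynomial identifies $\BB_G(\xi_w)$ with the set of $k$-points of the Hitchin base of $\MM_w$. In particular, this set is finite.

\begin{lemma}\label{elliptic-lem}
Assume that $G$ is semisimple.

\noindent
(i) For $a\in\BB_G(\xi_w)$, the group $\rho_a(\ov\Ga)$ has no nonzero invariants in $\ft$ or in $\La$.

\noindent
(ii) The stack $\MM_w$ is a smooth Deligne--Mumford stack of finite type, of dimension $2e(G)$ at every point.
\end{lemma}

\begin{proof}
(i) Set $\Si=\rho_a(\ov\Ga)$ and $b=\sum_{u\in\Si}u(a)$. Then $b$ is fixed by $\ov\Ga$, so $b\eta$ is a $\ft$-valued form on $\ov X$, regular away from $x$. Hence its residue $\sum_u u(\xi_w)$ vanishes. By genericity, $\ft^\Si=0$, and so $\La^\Si=0$.

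\noindent
(ii) Embed $\omega_X(x)$ into the square of a line bundle of large degree. Then $\MM_w$ becomes a closed substack of the Hitchin stack for this square. By (i), applied over finite extensions of $k$, it lies over the anisotropic locus. Over this locus the Hitchin stack is of finite type \cite[Sec.\ 6.1]{Ngo}.

The deformation complex at $(E,\phi)$ is $[\ad E\to\mathcal K]$, where $\mathcal K\subset\ad E\otimes\omega_X(x)$ is the subsheaf of sections with residue tangent to $\Omega_w$. Its Euler characteristic is $-2e(G)$. Both $H^0$ and the dual of $H^2$ consist of global sections of $\ad E$ commuting with $\phi$. Such a section defines an element of $\La\otimes F^s$ which is integral everywhere, hence constant. It is then fixed by $\rho_a(\ov\Ga)$, so it is zero by (i).
\end{proof}

\subsection{Automorphism groups}\label{aut-sec}

Until the end of this section $G$ is semisimple. Let $E$ be a $G$-bundle. We trivialize it at $x$ and set $R=\Aut(E)^0$ and $\fa=H^0(X,\ad E)$.

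The affine group $R$ is smooth, with Lie algebra $\fa$. Indeed, projecting $\Ad(h)$ orthogonally to $\ad(\fg)$ gives a map $G\to\fg$ which commutes with automorphisms and is \'etale at $1$. It identifies the formal neighborhood of $1$ in $R$ with that of $0$ in $\fa$.

For a semisimple element $s\in\fa$, let $\fm_s\subset\ad E$ be the kernel of $\ad(s)$. This is a subbundle, whose fibers are the Lie algebras of the (connected) centralizers of $s$. Let $\fz(s)$ be the set of semisimple $y\in\fa$ with $[y,\fm_s]=0$. Note that $\fz(s)$ determines $\fm_s$, which is its centralizer.

\begin{lemma}\label{flat-lem}
Let $s\in\fa$ be semisimple.

\noindent
(i) The set $\fz(s)$ is a linear subspace of $\Lie Q$, for every maximal torus $Q\subset R$ over $k$ with $s\in\Lie Q$.

\noindent
(ii) Identify $\ft$ with any Cartan subalgebra of $(\fm_s)_x$ over $\ov k$. Then evaluation at $x$ maps $\fz(s)\otimes\ov k$ isomorphically onto $\ft^\Si$, for some $\Si\subset\Aut(\Phi)$.

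\noindent
(iii) The number of nilpotent elements of $H^0(X,\fm_s)$ is $q^c$ times the number of maximal tori $Q\subset R$ over $k$ with $\fz(s)\subset\Lie Q$. Here $c$ depends only on $E$.
\end{lemma}

\begin{proof}
(i) In each fiber, an element $y\in\fz(s)$ lies in the center of $\fm_s$, so it is fixed by $Q$. The centralizer $Z_R(Q)$ is the product of $Q$ and a unipotent group. Since $y$ is semisimple, it lies in $\Lie Q$. Thus $\fz(s)$ is the common kernel of the weights of $Q$ on $\fm_s$.

\noindent
(ii) We work over $\ov k$. A torus $Q$ as in (i) exists by \cite[11.8]{Bor}, and it embeds into $G_x$. The centralizer of $s(x)$ fixes the image of $\fz(s)$ pointwise and permutes its own maximal tori transitively. So we may assume that $\ft$ corresponds to a maximal torus containing $Q$.

The centralizer of $Q$ in the group scheme of automorphisms of $E$ is a Levi subgroup scheme $L$. Its connected center is a torus over $\ov X$, with lattice $\La^{W_L}$ and with monodromy induced by elements of $\Aut(\Phi)$. The largest constant subtorus of this torus lies in $R$ and contains $Q$, so it equals $Q$. Therefore $\Lie Q=\ft^{\Si_0}$ for some $\Si_0\subset\Aut(\Phi)$. By the proof of (i), we can take for $\Si$ the group generated by $\Si_0$ and the reflections in the roots of $(\fm_s)_x$.

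\noindent
(iii) The group $R_s=Z_R(s)^0$ has Lie algebra $H^0(X,\fm_s)$. Its maximal tori are the maximal tori $Q\subset R$ with $s\in\Lie Q$, or equivalently with $\fz(s)\subset\Lie Q$. For such $Q$ one has $Z_R(Q)\subset R_s$.

A reductive group with $2N'$ roots has $q^{2N'}$ rational maximal tori \cite{St}, and its Lie algebra has $q^{2N'}$ rational nilpotent elements \cite{Spr2}. Taking the unipotent radical into account, we find that $R_s$ has $q^{\dim R_s-\dim Z_R(Q)}$ rational maximal tori and $q^{\dim R_s-\dim Q}$ rational nilpotent elements. So $c=\dim Z_R(Q)-\dim Q$.
\end{proof}

\subsection{The counting formula}\label{fourier-sec}

For a groupoid, $|\cdot|$ denotes the number of isomorphism classes weighted by $1/|\Aut|$.

\begin{prop}\label{count-prop}
For every generic family $\xi$ one has
$$A(G)=\frac{q^{-e(G)}}{|W|}\sum_{w\in W}\sgn(w)\,|\MM_w(k)|.$$
If $G$ is split, the same formula holds in each degree.
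\end{prop}

\begin{proof}
{\bf Step 1.} Fix a nontrivial additive character $\psi$ of $k$. For $y\in\fg_x(k)$ set
$$\theta(y)=\frac{q^{-N}}{|W|}\sum_w\sgn(w)\sum_{y'\in\Omega_w(k)}\psi(\langle y',y\rangle).$$
By Serre duality, the residues of sections of $\ad E\otimes\omega_X(x)$ form the orthogonal complement of the image of $\fa$ in $\fg_x$. Also, $|H^0(X,\ad E\otimes\omega_X)|=q^{(g-1)\dim G}|\fa|$. Hence the contribution of $E$ to the right-hand side is
$$\frac{\Theta(E)}{|\Aut(E)(k)|},\qquad\text{where }\ \Theta(E)=\sum_{y\in\fa}\theta(y(x)).$$
It suffices to show that $\Theta(E)=|R(k)|$ if $R$ is unipotent, and $\Theta(E)=0$ otherwise. By Lemma \ref{elliptic-lem}(ii), this also shows that the sum defining $A(G)$ is finite.

\medskip\noindent
{\bf Step 2.} Choose $y_w\in\Omega_w(k)$, with centralizer $T_w$. Let $y=s+n$ be the Jordan decomposition of $y\in\fg_x(k)$, and let $M$ be the centralizer of $s$. The theorem of Springer and Kazhdan (\cite{Spr1}, \cite{Kaz}; see also \cite[Ch.\ 7]{Let}) states that
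$$\sum_{y'\in\Omega_w(k)}\psi(\langle y',y\rangle)=\frac{\sgn(w)q^N}{|M(k)|}\sum_{h}\mathsf Q^M_{hT_wh^{-1}}(n)\,\psi(\langle\Ad(h)y_w,s\rangle).$$
Here $h$ runs over the elements of $G_x(k)$ with $hT_wh^{-1}\subset M$, and $\mathsf Q^M_T$ is the Green function. Every rational maximal torus $T\subset M$ equals $hT_wh^{-1}$ for exactly $|W|\,|T(k)|$ pairs $(w,h)$. Therefore
\begin{equation}\label{green-eq}
\frac1{|W|\,|M(k)|}\sum_{w,h}\mathsf Q^M_{hT_wh^{-1}}(n)=\sum_{T\subset M}\frac{|T(k)|}{|M(k)|}\mathsf Q^M_T(n)=1.
\end{equation}
The last equality is the expansion of the trivial character in \cite[7.14]{DL}.

\medskip\noindent
{\bf Step 3.} Let $\mathcal P$ be the set of subspaces $\fz(s)\subset\fa$. For $\fz\in\mathcal P$, set $\fz^\circ=\{s\mid\fz(s)=\fz\}$. Then $\fz$ is the disjoint union of the sets $\fz'^\circ$ with $\fz'\subset\fz$. Define a function $\mu$ on $\mathcal P$ by
$$\mu(0)=1,\qquad \sum_{\fz'\subset\fz}\mu(\fz')=0\ \text{ for }\fz\ne0.$$

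All $s\in\fz^\circ$ have the same $\fm_s$, and hence the same centralizer $M$ at $x$. Let $(w,h)$ be as in Step 2. By Lemma \ref{flat-lem}(ii) and genericity, the character $s\mapsto\psi(\langle\Ad(h)y_w,s(x)\rangle)$ is nontrivial on every nonzero $\fz'\in\mathcal P$ contained in $\fz$. So its sum over $\fz^\circ$ is $\mu(\fz)$, which does not depend on $(w,h)$. Now \eqref{green-eq} and Lemma \ref{flat-lem}(iii) give
$$\Theta(E)=q^c\sum_{Q}\ \sum_{\fz\subset\Lie Q}\mu(\fz),$$
where $Q$ runs over the maximal tori of $R$ over $k$.

Since $q>|\Phi|$, some rational element of $\Lie Q$ lies on no weight hyperplane, so $\Lie Q\in\mathcal P$. Hence the inner sum vanishes when $Q\ne1$. If $R$ is unipotent, we get $\Theta(E)=q^c=|R(k)|$.
\end{proof}

\section{Stabilization}\label{stab-sec}

In Sec.\ \ref{orbital-sec} we normalize the orbital integrals and recall the fundamental lemma. In Sec.\ \ref{prestab-sec} we rewrite the number of points of $\MM_w$, weighted by a character of the degree, in terms of $\ka$-orbital integrals. This follows the method of Langlands and Kottwitz (\cite{Lan}, \cite{Kot}); the weighting is a special case of the twisting in \cite{KS}. In Sec.\ \ref{transfer-sec} we pass to the endoscopic groups, and in Sec.\ \ref{proofA-sec} we prove Theorems A and D.

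We denote by $\A$ the adeles of $F$, by $\OO=\prod_v\OO_v$ the integral adeles, and by $q_v$ the cardinality of the residue field $k_v$. The symbol $\ker^i(F,\cdot)$ stands for the locally trivial classes in $H^i(F,\cdot)$.

\subsection{Orbital integrals}\label{orbital-sec}

Let $G$ be a group over $X$ and let $a\in\BB_G(\xi_w)$. Let $Y_a\subset\fg_F$ be the fiber of the Chevalley map over the image of $a$. It contains the point $\epsilon(a)$ of the Kostant section, whose centralizer is $T_a$. Let $\TT_a$ be the connected N\'eron model of $T_a$.

We give $G(\OO_v)$ and $\TT_a(\OO_v)$ volume $1$, and put the quotient measure on each $G(F_v)$-orbit in $Y_a(F_v)$. Equivalently, we take the measure given by the ratio of generating invariant forms on $G$ and on $\TT_a$, multiplied by $q_v^{2N}|\TT_a(k_v)|/|G(k_v)|$. An isogeny of tori of degree prime to $p$ is \'etale on N\'eron models \cite[7.3]{BLR}, and isogenous connected groups have the same number of $k_v$-points. So this measure does not change when $G$ is replaced by $G_{\ad}$, or by the simply connected cover $G_{\sco}$ of the derived group.

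When $T_a$ is anisotropic we set
\begin{equation}\label{m-eq}
m(T_a):=\frac{\vol(T_a(F)\backslash T_a(\A))\,|\ker^1(F,T_a)|}{|\wh T_a^\Ga|}=q^{-\chi(X,\Lie\TT_a)}L(1,X^*(T_a)).
\end{equation}
The equality is Ono's formula for the Tamagawa number of a torus, proved over function fields in \cite{Oes}. It shows that $m(T_a)$ is invariant under isogenies of degree prime to $p$.

Let $f_v$ be the characteristic function of $t_v^{-n_v}\fg(\OO_v)$, and set $f=\prod_vf_v$. We denote by $J^G_a(f_v)$ the integral of $f_v$ over $Y_a(F_v)$, and by $J_a^G(f)$ the product of these integrals. For elliptic $G$, the torus $T_a$ is anisotropic by Lemma \ref{elliptic-lem}(i) applied to $G_{\ad}$. So we can set
\begin{equation}\label{Sxi-eq}
S(G;\xi):=\frac{q^{-e(G)}}{|W|}\sum_{w\in W}\sgn(w)\sum_{a\in\BB_G(\xi_w)}m(T_a)J^G_a(f).
\end{equation}

Now let $G$ be semisimple, and let $T_{a,\sco}$ be the preimage of $T_a$ in $G_{\sco}$. Its dual torus is $\wh T/Z(\wh G)$. A point $\gamma\in Y_a(F_v)$ has an invariant $\inv(\gamma)\in H^1(F_v,T_{a,\sco})$ relative to $\epsilon(a)$. For $\ov\ka\in\wh T/Z(\wh G)$ fixed by $\rho_a(\Ga)$, we use the Tate--Nakayama pairing to define
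$$O_a^{\ov\ka}(f_v)=\int_{Y_a(F_v)}\langle\inv(\gamma),\ov\ka\rangle f_v(\gamma)\,d\gamma,\qquad O_a^{\ov\ka}(f)=\prod_vO_a^{\ov\ka}(f_v).$$

Lift $\ov\ka$ to an element $\wt\ka$ of the simply connected cover $\wh G_{\sco}$ of $\wh G$. Then $s\mapsto\rho_a(s)\wt\ka/\wt\ka$ is a cocycle with values in $Z(\wh G_{\sco})$, which is dual to the center $Z_{\sco}$ of $G_{\sco}$. By local Tate duality, it defines a character $\chi_{\ov\ka,v}$ of
$$G_{\ad}(F_v)/G_{\sco}(F_v)=H^1(F_v,Z_{\sco}).$$
Conjugation by $h\in G_{\ad}(F_v)$ shifts $\inv(\gamma)$ by the image of the class of $h$. Hence, with a suitable universal choice of sign in the duality,
\begin{equation}\label{equiv-eq}
O_a^{\ov\ka}(f_v\circ\Ad(h)^{-1})=\chi_{\ov\ka,v}(h)^{-1}O_a^{\ov\ka}(f_v).
\end{equation}
The group $G_{\ad}(\OO_v)$ maps onto the unramified classes. So $\chi_{\ov\ka,v}$ is trivial on it exactly when the cocycle is trivial on the inertia group. In that case, for an $F_v$-rational cocharacter $\lambda$ of the maximal torus of $G_{\ad}$, one has
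\begin{equation}\label{unram-eq}
\chi_{\ov\ka,v}(\lambda(t_v))=\lambda(z_v)^{\pm1},
\end{equation}
where $z_v$ is the value of the cocycle on a Frobenius element. The sign is again universal. It will not matter, because the Chevalley involution gives $A_d(G)=A_{-d}(G)$ for split $G$. We orient the degree so that the cocycle $s\mapsto z^{\deg s}$ corresponds to the character $h\mapsto z(\deg h)$ of $G(\A)$.

Set $\mathfrak D_G(a)=\prod_{\alpha\in\Phi}\alpha(a)$. We use the following two local theorems, which hold when $p$ exceeds twice the Coxeter number.

\begin{theorem}[Ng\^o {\cite[Thm.\ 1.11.1 and 1.12.7]{Ngo}}]\label{FL-thm}
Let $b$ be a regular element of a Cartan subalgebra over $F_v$, with integral characteristic polynomial.

\noindent
(i) Let $H$ be the group attached to an unramified endoscopic datum $(\ov\ka,\rho)$ of $G_{\sco}$ over $\OO_v$, and assume that $b$ comes from $H$. Then
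$$O_b^{\ov\ka}(1_{\fg(\OO_v)})=q_v^{\,v(\mathfrak D_G(b)/\mathfrak D_H(b))/2}\,J^H_b(1_{\mathfrak h(\OO_v)}).$$

\noindent
(ii) Let $G_1$ and $G_2$ be split of types $B_n$ and $C_n$, with Cartan subalgebras identified in the standard way. Then $J_b^{G_1}(1_{\fg_1(\OO_v)})=J_b^{G_2}(1_{\fg_2(\OO_v)})$.
\end{theorem}

In (ii), the measures on the two tori are matched through their Lie algebras. Since the tori are related by an isogeny of degree prime to $p$, this agrees with our normalization.

\subsection{The adelic formula}\label{prestab-sec}

In this subsection and the next one, $(G,z)$ is of one of two kinds: either $G$ is split semisimple and $z\in Z(\wh G)$, or $G$ is adjoint and $z=1$. We denote by $|\MM_w(k)|_z$ the count of $\MM_w(k)$ with each $(E,\phi)$ weighted by $z(\deg E)$.

\begin{prop}\label{prestab-prop}
One has
$$|\MM_w(k)|_z=\sum_{a\in\BB_G(\xi_w)}m(T_a)\sum_\ka O_a^{\ov\ka}(f),$$
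where $\ka$ runs over the elements of $\wh T$ with $\rho_a(s)\ka=z^{\deg s}\ka$ for all $s\in\Ga$.
\end{prop}

\begin{proof}
We use Poitou--Tate duality (see \cite{Mil}) and the vanishing of $H^1(F,G_{\sco})$ (see \cite{Har}). Let $Z$ be the kernel of $G_{\sco}\to G$. Its dual is $Z(\wh G)$.

\medskip\noindent
{\bf Step 1.} We have $\ker^1(F,Z(\wh G))=0$. For split $G$ this follows from Chebotarev's theorem. For adjoint $G$, Shapiro's lemma reduces it to the absolutely simple case. There $\Ga$ acts through a subgroup of $S_3$, whose Sylow subgroups are cyclic, and Chebotarev's theorem applies again.

By duality, $\ker^2(F,Z)=0$, so every $G$-bundle is generically trivial. Writing $\phi=\gamma\eta$, we get
$$|\MM_w(k)|_z=\sum_a\int_{G(F)\backslash G(\A)}K_a(h)\,z(\deg h)\,dh,\qquad K_a(h)=\sum_{\gamma\in Y_a(F)}f(\Ad(h)^{-1}\gamma).$$

\medskip\noindent
{\bf Step 2.} The quotient $D=G(F)\backslash G(\A)/G_{\sco}(\A)$ is the cokernel of $H^1(F,Z)\to H^1(\A,Z)$, so it is a compact abelian group. Give it the Haar measure of volume $1$. By the uniqueness of invariant measures, there is a constant $c_0$ such that
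$$\int_{G(F)\backslash G(\A)}K(h)\,dh=c_0\int_D\int_{G_{\sco}(F)\backslash G_{\sco}(\A)}K(h'h)\,dh'\,dh$$
for all $K$. The groups $G(\OO)$ and $G_{\sco}(\OO)$ have the same Tamagawa volume, so $c_0$ is the ratio of Tamagawa numbers $\tau(G)/\tau(G_{\sco})$. By Ono's relative formula (see \cite{BD}), this ratio is $|Z(\wh G)^\Ga|/|\ker^1(F,Z(\wh G))|$. Thus $c_0=|Z(\wh G)^\Ga|$.

\medskip\noindent
{\bf Step 3.} The $G_{\sco}(F)$-orbits on $Y_a(F)$ are parametrized by $H^1(F,T_{a,\sco})$. The image of this group in $\bigoplus_vH^1(F_v,T_{a,\sco})$ is the annihilator of the finite group $(\wh T/Z(\wh G))^\Ga$. Fourier inversion on this finite group, together with \eqref{m-eq} and \eqref{equiv-eq}, gives
$$\int_{G_{\sco}(F)\backslash G_{\sco}(\A)}K_a(h'h)\,dh'=m(T_a)\sum_{\ov\ka}O_a^{\ov\ka}(f)\prod_v\chi_{\ov\ka,v}(h_v)^{-1}.$$

Now multiply by $z(\deg h)$ and integrate over $D$. This selects those $\ov\ka$ whose class in $H^1(F,Z(\wh G))$ agrees at every place with that of $s\mapsto z^{\deg s}$. By Step 1, the two classes are then equal. Each such $\ov\ka$ has exactly $|Z(\wh G)^\Ga|=c_0$ lifts $\ka$ as in the statement.
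\end{proof}

\subsection{Transfer}\label{transfer-sec}

Let $(a,\ka)$ be as in Proposition \ref{prestab-prop}. Each $\rho_a(s)$ preserves $\Phi_\ka$. Let $\rho(s)$ be the unique element of $W_\ka\rho_a(s)$ that preserves $\Phi^+_\ka$. Then $\rho$ is a homomorphism.

\begin{lemma}\label{unram-lem}
If $O_a^{\ov\ka}(f)\ne0$, then $\rho$ factors through $\pi_1(X)$, and $(\ka,\rho)\in\EE(G,z)$.
\end{lemma}

\begin{proof}
The function $f_v$ is invariant under $G_{\ad}(\OO_v)$. By \eqref{equiv-eq}, the character $\chi_{\ov\ka,v}$ is trivial on this group. So the inertia group at $v$, which acts through $W$, fixes $\wt\ka$. The stabilizer of $\wt\ka$ in $W$ is $W_\ka$, because $\wh G_{\sco}$ is simply connected \cite{St}. Thus $\rho$ is unramified. Conditions (1) and (2) of Definition \ref{endo-def} are clear, and (3) follows from Lemma \ref{elliptic-lem}(i).
\end{proof}

For $(\ka,\rho)\in\EE(G,z)$, write $\rho(\sigma)=w_\rho\rho_G(\sigma)$ with $w_\rho\in W$. Let $\delta$ be the half-sum of the positive coroots. It is a cocharacter of $G_{\ad}$.

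\begin{lemma}\label{sign-lem}
If $(\ka,\rho)\in\EE(G,z)$, then $\chi_{\ov\ka,x}(\delta(t_x))=\sgn(w_\rho)$.
\end{lemma}

\begin{proof}
Set $u=\rho(\sigma)$, and write $\wt\ka=\exp(2\pi iy)$ and $uy=y+\zeta$. Since $u$ fixes $\ov\ka$, all the numbers $\alpha^\vee(\zeta)$ are integers. By \eqref{unram-eq}, the left-hand side is $(-1)^{2\delta(\zeta)}$. Consider the function
$$P(y')=\prod_{\alpha\in\Phi^+\setminus\Phi_\ka}\sin(\pi\alpha^\vee(y')),$$
which does not vanish at $y$. We compute $P(uy)$ in two ways.

Since $u$ preserves $\Phi_\ka^+$, all the positive roots made negative by $u^{-1}$ lie outside $\Phi_\ka$. Hence $P(uy)=\sgn(w_\rho)P(y)$.

For the same reason, $\sum_{\alpha\in\Phi_\ka^+}\alpha^\vee(\zeta)=0$. Hence $P(y+\zeta)=(-1)^{2\delta(\zeta)}P(y)$.
\end{proof}

\begin{lemma}\label{transfer-lem}
If $(\ka,\rho)\in\EE(G,z)$ and $H=H_{\ka,\rho}$, then
$$O_a^{\ov\ka}(f)=\sgn(w_\rho)\,q^{e(G)-e(H)}J_a^H(f).$$
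\end{lemma}

\begin{proof}
For $t\in F_v^*$, the elements $\epsilon(ta)$ and $t\epsilon(a)$ are conjugate by $\delta(t)^{\pm1}$. Since $2\delta$ is a cocharacter of $G_{\sco}$, we have $\chi_{\ov\ka,v}(\delta(t))^2=1$. Setting $b_v=t_v^{n_v}a$, we obtain
$$O_a^{\ov\ka}(f_v)=\chi_{\ov\ka,v}(\delta(t_v))^{n_v}\,O^{\ov\ka}_{b_v}(1_{\fg(\OO_v)}),\qquad J^H_a(f_v)=J^H_{b_v}(1_{\mathfrak h(\OO_v)}).$$
For $v\neq x$ the number $n_v$ is even, so the sign is $1$. For $v=x$ the sign is $\sgn(w_\rho)$, by Lemma \ref{sign-lem}.

Now apply Theorem \ref{FL-thm}(i) at every place. Since $\mathfrak D_G(a)/\mathfrak D_H(a)\in F^*$, the product formula shows that the total exponent of $q$ is
$$(|\Phi^+|-|\Phi_\ka^+|)\sum_vn_v\deg v=(|\Phi^+|-|\Phi^+_\ka|)(2g-1)=e(G)-e(H).\qedhere$$
\end{proof}

For a generic family $\xi$ for $G$, the elements $\xi^\rho_{w'}:=\xi_{w'w_\rho}$, with $w'\in W_\ka$, form a generic family $\xi^\rho$ for $H_{\ka,\rho}$.

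\begin{prop}\label{stab-prop}
One has
$$\sum_dz(d)A_d(G)=\sum_{(\ka,\rho)\in\EE(G,z)}\frac{|W_\ka|}{|W|}\,S(H_{\ka,\rho};\xi^\rho).$$
For non-split $G$, the left-hand side means $A(G)$.
\end{prop}

\begin{proof}
By Propositions \ref{count-prop} and \ref{prestab-prop}, the left-hand side equals
$$\frac{q^{-e(G)}}{|W|}\sum_{(w,a,\ka)}\sgn(w)\,m(T_a)\,O_a^{\ov\ka}(f).$$
By Lemma \ref{unram-lem}, we can group the nonzero terms according to $(\ka,\rho)\in\EE(G,z)$. Fix such a pair and set $H=H_{\ka,\rho}$. The corresponding $a$ are those with $\rho_a(s)\in W_\ka\rho(s)$ for all $s$. In other words, $w=w'w_\rho$ with $w'\in W_\ka$, and $a\in\BB_H(\xi^\rho_{w'})$. It remains to substitute Lemma \ref{transfer-lem}, use $\sgn(w)\sgn(w_\rho)=\sgn(w')$, and compare with \eqref{Sxi-eq}.
\end{proof}

\subsection{Proofs of Theorems A and D}\label{proofA-sec}

\begin{prop}\label{S-prop}
For every elliptic group $G$ and every generic family $\xi$,one has $S(G;\xi)=S(G)$.
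\end{prop}

\begin{proof}
We argue by induction on the number of roots.

Let $C$ be the connected center of $G$, and let $\xi'$ be the projection of $\xi$ to $G_{\ad}$. An element of $\BB_G(\xi_w)$ consists of an element $a'\in\BB_{G_{\ad}}(\xi'_w)$ and a section of $\Lie C\otimes\omega_X(x)$ with prescribed residue. The bundle $\Lie C$ has degree zero, and its dual has no sections since $G$ is elliptic. So there are exactly $q^{(g-1)\dim C}$ such sections, and this number equals $q^{e(G)-e(G_{\ad})}$. Moreover, $J^G_a(f)=J_{a'}^{G_{\ad}}(f)$, and by \eqref{m-eq},
$$m(T_a)=m(T_{a'})\cdot q^{(g-1)\dim C}L(1,X^*(C)).$$
Thus $S(G;\xi)$ and $S(G_{\ad};\xi')$ are related by rule (1) of Definition \ref{S-def}, and we may assume that $G$ is adjoint.

Now compare Proposition \ref{stab-prop} for $z=1$ with rule (2). The terms with non-central $\ka$ agree by the induction hypothesis. The remaining terms are $|Z(\wh G)^\Ga|$ copies of $S(G;\xi)$ in the first formula, and of $S(G)$ in the second.
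\end{proof}

\begin{proof}[Proof of Theorem A]
Combine Propositions \ref{stab-prop} and \ref{S-prop}.
\end{proof}

\begin{proof}[Proof of Theorem D]
After inverting $2$, the cocharacter lattices of the two groups are identified $W$-equivariantly. Choose a family $\xi$ which is generic for both. Then the sets $\BB(\xi_w)$ and the numbers $e(G)$ are the same for the two groups. The tori $T_a$ differ by isogenies of degree a power of $2$, so the numbers $m(T_a)$ agree. The integrals $J_a(f_v)$ agree by Theorem \ref{FL-thm}(ii) applied to $t_v^{n_v}a$. Thus the two sums \eqref{Sxi-eq} are equal term by term, and we conclude by Proposition \ref{S-prop}.
\end{proof}

\section{Dependence on the degree}\label{degree-sec}

By Theorem A, the count is independent of the degree if $\EE(G,z)$ is empty for all $z\ne1$. For the converse we have to exclude cancellation, which we do in Sec.\ \ref{size-sec}. We then prove Theorem B in Sec.\ \ref{proofB-sec} and Corollary C in Sec.\ \ref{proofC-sec}.

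\subsection{The size of the stable count}\label{size-sec}

\begin{lemma}\label{bc-lem}
Given $(G,z)$, there is $m_0\geq1$ such that for $m\equiv1\bmod m_0$, restriction to $\pi_1(X_m)$ identifies $\EE(G,z)$ with the analogous set for $X_m$.
\end{lemma}

\begin{proof}
Let $\Si$ be the finite group generated by $W$ and the image of $\rho_G$. The point $x$ splits the extension $\pi_1(X)\to\wh\Z$. So a homomorphism $\pi_1(X_m)\to\Si$ is a pair $(\ov\rho,u)$, where $\ov\rho\in\Hom(\pi_1(\ov X),\Si)$ and $u\in\Si$ conjugates $\ov\rho$ into its transform by $\sigma^m$.

Take $m_0$ divisible by $|\Si|$, by the order of $z$, and by the order of $\sigma$ as a permutation of the finite set $\Hom(\pi_1(\ov X),\Si)$. For $m\equiv1\bmod m_0$, the set of pairs and the conditions of Definition \ref{endo-def} are the same as for $m=1$. Restriction sends $(\ov\rho,u)$ to $(\ov\rho,u^m)=(\ov\rho,u)$.
\end{proof}

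\begin{prop}\label{size-prop}
Let $g\ge2$, and let $G$ be an elliptic group over $X$. There are $m_0\ge1$ and $c_1,c_2>0$ such that
$$c_1\,q^{m(g-1)\dim G}\le S(G,X_m)\le c_2\,q^{m(g-1)\dim G}$$
for all sufficiently large $m\equiv1\bmod m_0$.
\end{prop}

\begin{proof}
We use induction on the number of roots. By Weil's bounds, the $L$-value in rule (1) of Definition \ref{S-def} tends to $1$ as $m\to\infty$. So we may assume that $G$ is adjoint. By Lemma \ref{bc-lem} and the induction hypothesis, the terms of rule (2) with non-central $\ka$ are $O(q^{m(g-1)(\dim G-2)})$. Hence it suffices to prove the two bounds for $A(G,X_m)$.

If $m_0$ is divisible by the orders of all the elements $w\rho_G(\sigma)$, then a generic family for $X$ is also one for $X_m$. So Proposition \ref{count-prop} expresses $A(G,X_m)$ in terms of the $\F_{q^m}$-points of the fixed stacks $\MM_w$. By Lemma \ref{elliptic-lem}(ii), this gives
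\begin{equation}\label{upper-eq}
A(G,X_m)=O(q^{me(G)}).
\end{equation}
We need to improve the exponent by $N$.

The proof of Proposition \ref{count-prop} shows that every indecomposable bundle on $\ov X$ carries a Higgs field with residue in one of the orbits $\Omega_w$. So these bundles lie in an open substack $\mathcal U\subset\Bun_G$ of finite type. Let $\mathcal N$ be the stack of pairs $(E,y)$ with $E\in\mathcal U$ and $y\in H^0(X,\ad E)$ nilpotent. For absolutely indecomposable $E$, the number of such $y$ is $|\Aut(E)^0(k)|$. Hence $A(G,X_m)\le|\mathcal N(\F_{q^m})|$, and it is enough to show that
\begin{equation}\label{nil-dim-eq}
\dim\mathcal N\le(g-1)\dim G.
\end{equation}

Over $\ov k$, the nilpotent element $y$ determines at the generic point its canonical (Jacobson--Morozov) parabolic subgroup; see \cite{McN} for its rationality. This extends to a reduction $E_P$ of $E$ to a standard parabolic subgroup $P$. The corresponding grading $\fg=\bigoplus_i\fg_i$ has $\Lie P=\fg_{\ge0}$. The element $y$ is a section of $\fg_{\ge2}(E_P)$, and $\ad(y):\fg_{\ge0}(E_P)\to\fg_{\ge2}(E_P)$ is generically surjective.

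Consider the stack $\mathcal Y$ of pairs $(E_P,y)$ with these properties. Its deformation complex $[\fg_{\ge0}(E_P)\to\fg_{\ge2}(E_P)]$ has no $H^2$. Since $\deg\fg_0(E_P)=0$, the stack $\mathcal Y$ is smooth of dimension
$$(g-1)(\dim\fg_0+\dim\fg_1)-\deg\fg_1(E_P).$$
The map $\ad(y):\fg_{-1}(E_P)\to\fg_1(E_P)$ is a generic isomorphism between dual bundles, so $\deg\fg_1(E_P)\ge0$. Thus $\dim\mathcal Y\le(g-1)\dim G$. There are finitely many gradings, and the corresponding maps to the stack of nilpotent pairs are representable and jointly surjective on geometric points. This proves \eqref{nil-dim-eq}, and hence the upper bound.

For the lower bound, take a nonempty open substack of finite type in the neutral component of $\Bun_G$. It is smooth and geometrically irreducible, of dimension $(g-1)\dim G$. A decomposable bundle $E$ in it has a reduction to a proper standard Levi subgroup $L$. The bundles associated with this reduction by the $L$-summands of $\fg$ are direct summands of $\ad E$, so these reductions form a bounded family. The map $\Bun_L\to\Bun_G$ is representable, and
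$$\dim\Bun_L=(g-1)\dim L<(g-1)\dim G.$$
Hence a dense open substack consists of indecomposable bundles. The Lang--Weil estimate \cite{LW} now gives the lower bound.
\end{proof}

\subsection{Proof of Theorem B}\label{proofB-sec}

Suppose that $(\ka,\rho)\in\EE(G,z)$. Then
\begin{itemize}
\item[(a)] $z\ka$ is $W$-conjugate to $\ka$;
\item[(b)] the stabilizer of $\ka$ in $W$ has no nonzero invariants in $\La$.
\end{itemize}
For (b), note that this stabilizer contains $W_\ka$ and $\rho(\pi_1(\ov X))$.

\medskip\noindent
(1) We show that (a) and (b) force $z=1$. The assertion then follows from Theorem A by Fourier inversion on $\pi_1(G)$.

Let $\wh G=\SL_n/\mu_l$. Lift $\ka$ to $\SL_n$, and let $\mu_j$ be the group of scalars that preserve its multiset of eigenvalues. This group acts freely on the set of distinct eigenvalues. The stabilizer of $\ka$ in $W$ permutes this set through $\mu_j\cap\mu_l$, and it does so transitively by (b). Hence $\mu_j\subset\mu_l$. By (a), the element $z$ has a lift in $\mu_j$, so $z=1$.

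Let $G=\SO_{2n+1}$ or $\SO_{2n}$ with $n$ odd, so that $\wh G=\Sp_{2n}$ or $\SO_{2n}$. Write $\ka=(\ka_1,\ldots,\ka_n)$. If $\ka$ had an eigenvalue $c\ne\pm1$, then its stabilizer would fix the nonzero vector
$$\sum_{\ka_i=c}e_i-\sum_{\ka_i=c^{-1}}e_i,$$
contrary to (b). So all $\ka_i=\pm1$. For $z=-1$, condition (a) would then say that the two signs occur equally often, which is impossible for odd $n$.

\medskip\noindent
(2) We claim that in each remaining case, some element of $Z(\wh G_{\sco})$ with nontrivial image $z\in Z(\wh G)$ fixes a vertex of the extended Dynkin diagram.

If $\wh G$ is of type $B_n$ with $n\ge2$, $C_{2n}$, $D_{2n}$, $E_6$ or $E_7$, there is a vertex fixed by the whole center. The only other case is $\wh G=\operatorname{Spin}_{2n}$ with odd $n\ge5$. There the kernel of the map to $\SO_{2n}$ fixes all the interior vertices. This proves the claim.

Such a vertex gives $\ka\in\wh T$ for which $\Phi_\ka$ has full rank and $z\ka=u\ka$ for some $u\in W$. Multiplying $u$ by an element of $W_\ka$, we may assume that it preserves $\Phi_\ka^+$. Then $\rho(s)=u^{\deg s}$ defines an element of $\EE(G,z)$. By Theorem A, Lemma \ref{bc-lem} and Proposition \ref{size-prop},
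$$\sum_dz(d)A_d(G,X_m)>0$$
for all large $m$ in an arithmetic progression. Since $z\ne1$, the function $d\mapsto A_d(G,X_m)$ is not constant.
\qed

\begin{remark}
In case (1), the inner sum in Proposition \ref{prestab-prop} is empty for $z\ne1$. So each of the stacks $\MM_w$ has the same number of points in every degree. In particular, this part of Theorem B does not use the fundamental lemma.
\end{remark}

\subsection{Proof of Corollary C}\label{proofC-sec}

Let $G$ be any quasi-split adjoint group defined over $k$, and let $(\ka,\rho)\in\EE(G,z)$. Since $\wh G$ is simply connected, the stabilizer of $\ka$ in $W$ is $W_\ka$. Therefore $\rho$ is trivial on $\pi_1(\ov X)$, it is determined by $\ka$, and $\Phi_\ka$ has full rank.

The $W$-orbits of elements $\ka$ with $\Phi_\ka$ of full rank correspond to the vertices of the fundamental alcove of $\wh G$. Each such orbit has $|W|/|W_\ka|$ elements. An orbit occurs in $\EE(G,z)$ exactly when it is fixed by $z^{-1}\rho_G(\sigma)$. In that case $\rho(\sigma)$ is the linear part of the corresponding automorphism of the alcove. For split simple $G$, Theorem A thus becomes the first assertion of the corollary.

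The same description shows that, for groups defined over $k$, rule (2) of Definition \ref{S-def} is a sum over the Frobenius-fixed vertices of the alcove. Both these vertices and the numbers $A(G)$ are compatible with products and with restriction of scalars. By induction on the number of roots, we get
$$S(G_1\times G_2)=S(G_1)S(G_2),\qquad S(\operatorname{Res}_{\F_{q^m}/k}G,X)=S(G,X_m).$$

For $G=\PGL_n$, the center permutes the vertices simply transitively, so $S(\PGL_n)=a_n(X)$. For $G=\SO_5$, the nontrivial central element fixes only the middle vertex, and it swaps the two remaining factors of type $A_1$. For $G=E_6$, each nontrivial central element fixes only the branch vertex, and it permutes the three remaining factors of type $A_2$ cyclically. So for $z\ne1$, the sum $\sum_dz(d)A_d$ equals $a_2(X_2)$ in the first case and $a_3(X_3)$ in the second. The two identities follow by Fourier inversion.
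\qed

\medskip

Taking $z=1$ in Corollary C, we also get
\begin{align*}
A(\SO_5)&=2S(\SO_5)+a_2^2,\\
A(\SO_7)&=2S(\SO_7)+2a_2\,S(\SO_5),\\
A(\PSp_6)&=2S(\PSp_6)+a_2^3+a_4.
\end{align*}
Together with Theorem D, this gives the relation stated in the introduction.

\appendix

\section{Examples in genus one}\label{ell-app}

The examples below are not used in the proofs. Let $X$ be an elliptic curve with $t$ rational points of order two. By Atiyah's classification \cite{At}, $a_n(X_m)=1$ for all $n$ and $m$.

Let $U_j$ be the indecomposable unipotent bundle of rank $j$. An indecomposable orthogonal bundle on $\ov X$ is an orthogonal sum of pairwise non-isomorphic bundles $U_j\otimes L$, with $j$ odd and $L^2\simeq\OO_{\ov X}$. Its determinant is trivial when the three nontrivial $L$ occur in its composition series with multiplicities of the same parity. This parity is then the degree of the bundle.

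In rank $5$, the possible ranks of the summands are $(5)$ and $(3,1,1)$. Counting the Frobenius-fixed classes, we get
$$A_0(\SO_5)=1+t,\qquad A_1(\SO_5)=t.$$
The difference is $a_2(X_2)=1$, as in Corollary C.

In rank $7$, the type $(7)$ gives one class of degree $0$, and the type $(3,1,1,1,1)$ gives one class of degree $1$. Each of the types $(5,1,1)$ and $(3,3,1)$ gives $t$ classes in each degree. Thus
$$A_0(\SO_7)=A_1(\SO_7)=1+2t,$$
as in Theorem B(1).

\end{document}
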